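# Two short proofs for the theta map in genus 2 and in rank 3

Claude

*Autonomous unpublished manuscript*

## Introduction

Fix a smooth projective complex curve $C$ of genus $g\ge 2$. We write $J^d$ for its variety of line bundles of degree $d$, and $\Theta\subset J^{g-1}$ for the divisor of effective classes. Semi-stable bundles of rank $r$ with trivial determinant have an irreducible projective moduli space $\mathcal{SU}_C(r)$, of dimension $(r^2-1)(g-1)$. For such a bundle $E$, the condition $H^0(E\otimes L)\neq0$ on $L\in J^{g-1}$ is locally the vanishing of a determinant. Unless this determinant is identically zero, it defines the *theta divisor* $\Theta_E\in|r\Theta|$. The resulting rational map
$$\theta:\mathcal{SU}_C(r)\dashrightarrow|r\Theta|$$
is the one given by the sections of the ample determinant line bundle [B-N-R]. We give new proofs of the two theorems on $\theta$ obtained by Beauville in [B1]. The first concerns genus 2, where source and target both have dimension $r^2-1$.

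**Theorem A.** *If $g=2$, the map $\theta$ is dominant, hence generically finite. Some of its fibres have dimension at least $[r/2]-1$.*

Beauville proves dominance by induction on $r$, with a parameter count for the stable bundles whose theta divisor contains $\Theta$. A second proof, due to Brivio and Verra [B-V1], uses the Brill–Noether theory of curves in the Jacobian. Here we write the equation of $\Theta_E$ as an explicit $r\times r$ determinant and differentiate it at one matrix (§1). Symmetric matrices then give the large fibres (§2). The numerical count in §2 is Beauville's, but we do not need the moduli space of symplectic bundles.

Our bundles are elementary transforms of the trivial bundle. This parametrization is classical [T]; see [B-B] for its use on $\mathcal{SU}_C(r)$. The determinant is a relative of the Plücker forms of [B-V2].

**Theorem B.** *The map $\theta:\mathcal{SU}_C(3)\to|3\Theta|$ is a finite morphism if $g=3$, and in fact for every $g\ge2$.*

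Raynaud [R] proved this in genus 2, and for a general curve of any genus. In genus 3, Beauville deduces it from a list of the stable bundles with $\Theta_E\supset\Theta$, which rests on Morin's classification of families of pairwise incident planes in $\mathbb P^5$. Our argument (§3) needs no classification, and does not recover that list. It makes no use of the genus, so it also proves Conjecture 6.2 of [B2]. Counterexamples for $g\geq 5$ were announced in the preprint [H]; Remark 3.5 locates the error there.

In the spirit of Raynaud's treatment of rank 2, we follow the sub-bundle spanned by the sections of a general twist of $E$. The new step is Lemma 3.2. Its proof uses the classical endomorphism of an abelian variety attached to a curve and a divisor [M].

*Notations.* We put $J=J^0$, view $C$ inside $J^1$, and use additive notation for points of the varieties $J^d$. The canonical bundle of $C$ is $K$. A bundle of integral slope $\mu$ has its theta divisor, when it exists, in $J^{g-1-\mu}$. A bundle with a theta divisor is semi-stable, by Riemann–Roch.

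## 1. Genus 2: a determinantal equation

Throughout §§1 and 2 the genus is 2. The theta divisor is then $C$ itself, and its self-intersection is 2.

**Proposition 1.1.** *The image of $\theta$ has dimension $r^2-1$.*

(1.2) Put $n=r-1$. Take distinct points $p_0,\dots,p_n,q_0,\dots,q_n$ of $C$ and a matrix $A=(a_{ij})_{0\le i,j\le n}$ with no zero column. Let $F_A\subset\mathcal O_C^r$ be the sheaf of those $(f_0,\dots,f_n)$ which satisfy the $2r$ conditions
$$f_i(p_i)=0\quad(0\le i\le n),\qquad \sum_i a_{ij}f_i(q_j)=0\quad(0\le j\le n).$$
It is a bundle of slope $-2$, with determinant $\mathcal O_C(-\sum(p_i+q_i))$.

Let $N$ be a line bundle with $h^0(N)=2$. Choose a basis $s,s'$ of $H^0(N)$, trivialize $N$ at the $2r$ points, and put
$$t_{ij}=s(p_i)s'(q_j)-s'(p_i)s(q_j).$$
Then $H^0(F_A\otimes N)$ is the kernel of a map $H^0(N)^r\to\mathbb C^{2r}$ with matrix $\begin{pmatrix}P&P'\\ Q&Q'\end{pmatrix}$. Here $P=\operatorname{diag}(s(p_i))$ and $Q_{ji}=a_{ij}s(q_j)$, and $P',Q'$ are defined likewise with $s'$. Since $P$ and $P'$ commute, the determinant is $\det(Q'P-QP')$, that is,
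$$\Delta(A)=\det(a_{ij}t_{ij})=\sum_\sigma \operatorname{sgn}(\sigma)\Big(\prod_i a_{i\sigma(i)}\Big)\,m_\sigma,\qquad m_\sigma:=\prod_i t_{i\sigma(i)}.$$

Now let $N$ vary in $J^3$, where $h^0(N)=2$ and $h^1(N)=0$. The zero locus of $t_{ij}$ is the curve $\Theta_{ij}=p_i+q_j+C$. A change of basis or of trivializations multiplies all the $m_\sigma$ by the same unit, so they are sections of a single line bundle on $J^3$. When the section $\Delta(A)$ is non-zero, its divisor $D_A$ is the theta divisor of $F_A$.

We will also use the curve $\Gamma=K+C\subset J^3$. A point $x$ is a base point of $|N|$ if and only if $N=K+x$.

**Lemma 1.3.** *For general points $p_i,q_i$, the $n^2+1$ sections*
$$m_{\rm id},\qquad m_{(0\,i)},\qquad m_{(0\,i\,j)}\qquad(1\le i,j\le n,\ i\ne j)$$
*are linearly independent.*

*Proof.* Consider a relation among them, with coefficients $c_\sigma$, and fix $1\le i<j\le n$. The curves $\Theta_{kk}$ are general translates of $C$. So $\Theta_{ii}$ and $\Theta_{jj}$ meet in two distinct points, which lie neither on $\Gamma$ nor on another $\Theta_{kk}$.

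Let $N$ be one of these points. Choose non-zero sections $s$ and $s'$ of $N$ vanishing on $p_i+q_i$ and on $p_j+q_j$ respectively. They form a basis because $\deg N=3$, and they have no common zero because $N\notin\Gamma$. Every monomial in our list contains $t_{ii}$ or $t_{jj}$, and so vanishes at $N$, except for two:
$$m_{(0\,i\,j)}(N)=-\gamma\, s(p_0)s'(q_0),\qquad m_{(0\,j\,i)}(N)=\gamma\, s'(p_0)s(q_0),$$
where
$$\gamma=s'(p_i)s'(q_i)s(p_j)s(q_j)\prod_{k\ne0,i,j}t_{kk}(N)\neq0 .$$
With $f=s/s'$, the relation therefore gives
$$c_{(0\,i\,j)}\,f(p_0)=c_{(0\,j\,i)}\,f(q_0).$$

The second point gives the same equation for another function $\tilde f$. It is not proportional to $f$, since their polar divisors belong to different classes. Neither function depends on $p_0,q_0$, which are general, so the two equations are independent. Thus $c_{(0\,i\,j)}=c_{(0\,j\,i)}=0$.

Among the remaining monomials, $m_{(0\,i)}$ is the only one that does not vanish along $\Theta_{ii}$. Hence $c_{(0\,i)}=0$ for all $i$, and then $c_{\rm id}=0$. ∎

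(1.4) *Proof of Proposition 1.1.* Fix general points $p_i,q_i$. Let $A_0$ have entries 1 on the diagonal, in row 0 and in column 0, and entries 0 elsewhere. In a row $k\geq1$, the only non-zero entries of $A_0$ are in columns $0$ and $k$. So just one permutation contributes to each of the following derivatives at $A_0$:
$$\frac{\partial\Delta}{\partial a_{00}}=m_{\rm id},\qquad \frac{\partial\Delta}{\partial a_{0i}}=-m_{(0\,i)},\qquad \frac{\partial\Delta}{\partial a_{ij}}=m_{(0\,i\,j)}\qquad(i,j\ge1,\ i\neq j).$$
By the lemma, the image of $\Delta$ has dimension at least $n^2+1$. The divisors $D_A$ thus form a family of dimension at least $n^2$.

Next, $D_A$ passes through the $2r$ points $K+p_i$, $K+q_i$ of $\Gamma$, because at each of them a row or a column of $(t_{ij})$ vanishes. For general $A$ it does not contain $\Gamma$, as the case $A=I$ shows. Since $D_A\cdot\Gamma=2r$, the divisor $D_A$ determines the $2r$ points up to order. Letting these points vary, we get a family of divisors on $J^3$ of dimension at least
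$$n^2+2r=r^2+1.$$

Finally, choose $M\in J^2$ such that $E=F_A\otimes M$ has trivial determinant. Then $D_A$ is the translate of $\Theta_E$ by $M$. Hence $\dim\operatorname{Im}\theta+2\ge r^2+1$. ∎

## 2. Symmetric matrices

The next statement completes the proof of Theorem A.

**Proposition 2.1.** *The map $\theta$ has a fibre of dimension at least $[r/2]-1$.*

*Proof.* The map $E\mapsto E\oplus\mathcal O_C$ is injective on moduli spaces and adds $\Theta$ to the theta divisor. So we may assume that $r$ is even.

Let $\iota$ be the hyperelliptic involution. In (1.2), take $q_i=\iota(p_i)$, and take $A$ symmetric with $a_{ii}=1$. Then $E_A=F_A\otimes K$ has trivial determinant. These data form an irreducible variety of dimension $r(r+1)/2$. We restrict to the open subset where the following three conditions hold; each of them holds somewhere.

- The section $\Delta(A)$ is non-zero on $J^3$. This holds for $A=I$.
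- All minors of $A$ are non-zero, so that any $r$ of the $2r$ linear forms defining $F_A$ are independent. This holds for the Cauchy matrix $(1/(i+j+1))$, rescaled symmetrically to have unit diagonal.
- $H^0(E_A)=0$. Indeed, for $N=K$ we can take $t_{ij}=z(p_j)-z(p_i)$, where $z:C\to\mathbb P^1$ is the double cover. For general $A$, the matrix $(a_{ij}t_{ij})$ is then a general skew-symmetric matrix of even size, so it is invertible.

By Riemann–Roch and Serre duality, the last condition gives $\dim\operatorname{Hom}(F_A,\mathcal O_C)=r$. Thus *every homomorphism $F_A\to\mathcal O_C$ is the restriction of a constant linear form on $\mathcal O_C^r$.*

a) *The bundle $F_A$ is stable.* Suppose it has a quotient bundle $G$ of rank $m$, with $0<m<r$, and degree at most $-2m$. By Riemann–Roch there are $m$ independent homomorphisms $G\to\mathcal O_C$. They come from a constant surjection $\pi:\mathcal O_C^r\to\mathcal O_C^m$, and $G\cong\pi(F_A)$ since both have rank $m$. The colength of $\pi(F_A)$ in $\mathcal O_C^m$ is the number of our $2r$ linear forms that factor through $\pi$, which is at most $m$. So $\deg G\ge -m$, a contradiction.

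b) *The bundles $E_A$ fill a subset of dimension $r(r+1)/2$ of $\mathcal{SU}_C(r)$.* An isomorphism $F_A\to F_{A'}$ between two members of the family extends to an automorphism of $\mathcal O_C^r$. So the two sets of $2r$ points coincide. If they are also numbered in the same way, the automorphism is diagonal, and $a'_{ij}=\lambda_ia_{ij}\mu_j$ for some scalars with $\lambda_i\mu_i=1$. Then $(a'_{ij})^2=a'_{ij}a'_{ji}=a_{ij}^2$. Each isomorphism class therefore occurs finitely many times, and a) gives the assertion.

c) *Their theta divisors are symmetric.* We have $t_{ij}(\iota^*N)=-t_{ji}(N)$, so $\iota^*$ changes $(a_{ij}t_{ij})$ into minus its transpose. Hence $\Theta_{E_A}$ is invariant under $L\mapsto\iota^*L=K-L$. For even $r$, the spaces of even and odd theta functions of order $r$ have dimensions $r^2/2+2$ and $r^2/2-2$ ([B-L], §4.6). So these divisors lie in a subvariety of $|r\Theta|$ of dimension $r^2/2+1$.

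By b) and c), some fibre of $\theta$ has dimension at least
$$\frac{r(r+1)}2-\Big(\frac{r^2}2+1\Big)=\frac r2-1.\qquad ∎$$

## 3. Rank 3, any genus

From now on $g\ge2$ is arbitrary.

**Theorem 3.1.** *Let $E$ be a bundle of rank $r\le3$ on $C$. Assume that $\chi(F)\le0$ for every sub-bundle $F$ of $E$, including $E$ itself. Then $H^0(E\otimes\alpha)=0$ for general $\alpha\in J$.*

This applies to any semi-stable bundle of rank 3 and slope $g-1$. So every point of $\mathcal{SU}_C(3)$ has a theta divisor, and $\theta$ is defined everywhere. It is finite because $\theta^*\mathcal O(1)$ is ample. Theorem B follows.

We identify all tangent spaces of the varieties $J^d$ with one vector space $T$. The tangent lines $T_pC$ span $T$, since the canonical curve is non-degenerate. Consequently:

$(*)$ *A rational map on $J^1$ which is constant on $\alpha+C$ for general $\alpha\in J$ is constant.*

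The key point is that a hypersurface of translates is enough.

**Lemma 3.2.** *Let $D\subset J$ be an irreducible hypersurface. Then $D+C=J^1$, and a rational function $w$ on $J^1$ which is constant on $\delta+C$ for general $\delta\in D$ is constant.*

*Proof.* If $D+C\ne J^1$, then $D+C=D+p$ for every $p\in C$. So $D$ is invariant under $C-C$, which is absurd because $C-C$ generates $J$.

The addition map $D\times C\to J^1$ is therefore generically étale, of some degree $d\ge1$. Near a general point of $J^1$ it has $d$ local analytic inverses:
$$\beta=\delta_i(\beta)+p_i(\beta),\qquad \delta_i(\beta)\in D,\quad p_i(\beta)\in C\qquad(1\le i\le d).$$
The differential $\pi_i$ of $p_i$ is the projection of $T$ onto the line $T_{p_i}C$ along the hyperplane $T_{\delta_i}D$. It has trace 1.

The sum $\beta\mapsto\sum p_i(\beta)$ is a rational map from $J^1$ to $J^d$. Like every rational map between abelian varieties, it is a homomorphism up to translation. Thus its differential
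$$u=\pi_1+\dots+\pi_d$$
is independent of $\beta$, and $u(T)$ is the tangent space of an abelian subvariety $B\subset J$. The hypothesis gives $dw\circ\pi_i=0$ for all $i$. Hence $dw\circ u=0$, and $w$ is invariant under $B$.

If $D$ were also invariant under $B$, we would have $\pi_iu=0$ for all $i$, hence $u^2=0$. This is impossible, since $\operatorname{Tr}u=d\neq0$. Therefore $D+B=J$. It follows that $w$ is constant on a general translate of $C$, and $(*)$ applies. ∎

**Lemma 3.3.** *Let $\varphi:J\dashrightarrow\mathbb P^2$ and $\psi:J^1\dashrightarrow(\mathbb P^2)^*$ be rational maps. Assume that the point $\varphi(\alpha)$ lies on the line $\psi(\alpha+p)$ for general $(\alpha,p)\in J\times C$. Then $\varphi$ or $\psi$ is constant.*

*Proof.* By continuity, the incidence holds wherever both terms are defined. Suppose that neither map is constant, and let $o$ be the intersection point of two distinct lines in the image of $\psi$. Choose a line $\ell$ which avoids $o$ and meets the image of $\varphi$ without containing it. Then
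$$w(\beta)=\psi(\beta)\cap\ell$$
defines a non-constant rational map $J^1\dashrightarrow\ell\cong\mathbb P^1$.

In the domain of $\varphi$, the preimage of $\ell$ is a non-empty hypersurface. Let $D$ be the closure of one of its components. For general $(\delta,p)\in D\times C$, the point $\delta+p$ is general in $J^1$, and $w(\delta+p)=\varphi(\delta)$. This contradicts Lemma 3.2. ∎

(3.4) *Proof of Theorem 3.1.* We use induction on $r$, the case $r=0$ being trivial. If the conclusion fails, then $H^0(E\otimes\alpha)\ne0$ for all $\alpha\in J$, by semicontinuity.

For a line bundle $\xi$, let $S_\xi$ be the sub-bundle of $E$ such that $S_\xi\otimes\xi$ is generically spanned by $H^0(E\otimes\xi)$. Then
$$S_\alpha\subset S_{\alpha+p}\qquad(\alpha\in J,\ p\in C).$$
For $k=0,1$, choose a dense open set $U_k\subset J^k$ on which $h^0(E\otimes\xi)$ and the rank $r_k$ of $S_\xi$ are constant. We have $1\le r_0\le r_1$.

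We claim that $r_1<r$. Since $\chi(E)\le0$, we have $H^1(E\otimes\alpha)\neq0$ for every $\alpha$, so there is a non-zero homomorphism $t:E\otimes\alpha\to K$. It sends the sections of $E\otimes\alpha(p)$ to sections of $K(p)$, and all of these vanish at $p$. Hence, for $p$ not a zero of $t$ and $\beta=\alpha+p$, the sections of $E\otimes\beta$ do not span its fibre at $p$. The pairs $(\beta,p)$ obtained in this way are dense in $J^1\times C$, and spanning is an open condition on $U_1\times C$. This proves the claim.

The map $\xi\mapsto S_\xi$ is constant neither on $U_0$ nor on $U_1$. Otherwise a fixed sub-bundle $F$ of rank less than $r$ would contain $S_\alpha$ for general $\alpha$. We would then have $H^0(F\otimes\alpha)\neq0$, against the induction hypothesis.

Fix a general point $x\in C$. Evaluating sections at $x$, we obtain two non-constant rational maps $\xi\mapsto(S_\xi)_x$ into Grassmannians,
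$$\varphi:J\dashrightarrow\mathbb G(r_0,E_x),\qquad \psi:J^1\dashrightarrow\mathbb G(r_1,E_x),$$
with $\varphi(\alpha)\subset\psi(\alpha+p)$. If $r_0=r_1$, then $\psi$ is constant on the general curve $\alpha+C$, which contradicts $(*)$. Otherwise $(r_0,r_1,r)=(1,2,3)$, which contradicts Lemma 3.3. ∎

*Remarks 3.5.* a) The bound on the rank is sharp. There are semi-stable bundles of rank 4 and degree 0 without theta divisor in genus 2 [R], and on every hyperelliptic curve [P].

b) The preprint [H] announces stable bundles of rank 3 without theta divisor on bielliptic curves of genus at least 5. Its construction contains a sign error. In the notation of [H], $f:X\to Z$ is the bielliptic cover and $K_X=f^*K_1$. One considers the extension of $f^*E$ by $K_X$ whose class spans the annihilator of the hyperplane $H^0(Z,E)\subset H^0(X,f^*E)$.

Since $H^1(Z,K_1)=0$, this annihilator is the pull-back of the line $H^1(Z,E^*\otimes K_1)$. The class is therefore invariant for the linearizations pulled back from $Z$. Lemma 4.5 of [H], on which the rest of the construction depends, takes it to be anti-invariant.
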